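\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CG}{\mathcal{G}}\newcommand{\bT}{\mathbb{T}}
\newcommand{\sS}{\mathscr{S}}\newcommand{\sL}{\mathscr{L}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fM}{\mathfrak{M}}\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Tb}{\overline{T}}\newcommand{\Pb}{\overline{\Pi}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bff}{\mathbf{f}}
\newcommand{\bE}{\mathbf{E}}\newcommand{\bG}{\mathbf{G}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}\newcommand{\bV}{\mathbf{V}}\newcommand{\bW}{\mathbf{W}}
\newcommand{\rf}{\mathrm{f}}\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
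\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Fil}{Fil}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Anticyclotomic Iwasawa theory of non-CM elliptic curves at non-split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
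Let $f$ be a non-CM newform of weight two, for instance that of an elliptic curve, and let $p\geq5$ be inert or ramified in an imaginary quadratic field $K$. We assume that the residual representation of $f$ is irreducible at $p$, and allow any power of $p$ in the level. Under hypotheses on the Galois image, the tame level and the class number, we formulate and prove integral anticyclotomic main conjectures for both signs of the functional equation. The Selmer structures at $p$ form a projective line of Lagrangians passing through the Bloch--Kato subgroups. This line is parametrised by toric vectors in the $p$-adic local Langlands representation of $f$, and each of its points carries a bounded $p$-adic $L$-function or a norm compatible Heegner class. Additive reduction of supercuspidal type is included.

The proof shows that the toric periods of the forms obtained from $f$ by level raising are the coordinates of a pure spinor. Its primitivity is deduced from Kato's main conjecture in small weight, the local sign decomposition, and a symmetry of Kummer classes of CM points.
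\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper formulates and proves anticyclotomic main conjectures for non-CM elliptic curves at inert and ramified primes, where the reduction may be additive. The local result is Theorem~\ref{thm-local}. The global results are Theorem~\ref{thm-main} and Corollary~\ref{cor-finite}.

\subsection{Context}
A main conjecture involving a $p$-adic $L$-function requires a local condition at $p$ over the Iwasawa algebra. For a symplectic self-dual deformation, Burungale, Kobayashi, Nakamura and Ota \cite{BKNO2} propose to look for it among the Lagrangians of local Iwasawa cohomology that are related to the Bloch--Kato subgroups. As a test case they treat a CM elliptic curve at a prime ramified in the CM field. There the local cohomology has rank two, its two Lagrangians are labelled by $\varepsilon$-constants \cite{BKNO1}, and the main conjecture follows from Rubin's theorem on elliptic units.

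Three things change without complex multiplication. The local cohomology has rank four, so its Lagrangians move in families, and a sign no longer determines the Bloch--Kato subgroup. If $p^2$ divides the level, then $U_p$ kills the newform, and the usual theta elements and Heegner points have trace zero along the tower. Finally, there is no substitute for the elliptic units.

The known results rely on ordinarity or on good reduction. The ordinary theory is due to Bertolini--Darmon \cite{BD}, Howard \cite{Ho}, Skinner--Urban \cite{SU} and others. Lei--Neamti \cite{LN} recently proved one divisibility at additive, potentially ordinary primes. At good supersingular primes unramified in $K$, signed main conjectures are studied in \cite{DI,CW,BBL,BLV}. Bertolini--Longo--Venerucci \cite{BLV} prove them for elliptic curves, except for one of the signs at inert primes, where they obtain a divisibility. We know of no earlier formulation with a $p$-adic $L$-function for a non-CM form which is supercuspidal at $p$, or which is non-ordinary at a prime ramified in $K$.

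\subsection{Main results}
\subsubsection{Set-up}
Let $p\ge5$, and let $K$ be an imaginary quadratic field of discriminant $D_K$ and character $\eta_K$. We suppose that $p$ does not split in $K$ and does not divide its class number. Put $\Psi=K\otimes\Q_p$. Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension, with layers $K_j$ and Galois group $\Gamma$, and put $\Gamma_j=\Gamma^{p^j}$.

Let $f\in S_2(\Gamma_0(Np^s))$ be a newform, with $p\nmid N$ and $s\geq0$. Let $\CO$ be the integer ring of a large enough $p$-adic coefficient field, with uniformiser $\varpi$ and residue field $\F$. Let $T$ be a lattice in the Galois representation of $f$, normalised to have cyclotomic determinant. Put $\Tb=T/\varpi$ and $W=T\otimes\Q_p/\Z_p$. The following is in force throughout.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item The image of $G_\Q$ on $T$ contains a conjugate of $\GL_2(\Z_p)$, and $\Tb|_{G_{\Q_p}}$ is absolutely irreducible.
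\item $N$ is squarefree and prime to $D_K$, and $\Tb$ is ramified at every $\ell\mid N$. We write $N=N^+N^-$, where the primes dividing $N^+$ split in $K$ and those dividing $N^-$ are inert.
\item We have $a_\ell(f)=-1$ for some $\ell\mid N^+$.
\end{enumerate}
\end{assumption}

The pair $(f,K)$ is \emph{definite} if $N^-$ has an odd number of prime factors, and \emph{indefinite} otherwise. For an elliptic curve, the condition at $p$ in (1) holds at supersingular primes. It also holds at many additive primes, for example if $p\equiv2\bmod3$ and the curve is $p$-adically close to $y^2=x^3+p$. In that example $f$ is supercuspidal at $p$.

Put $\Lambda=\CO[\![\Gamma]\!]$ and $\bT=T\otimes\Lambda$, so that $H^1(K,\bT)=\varprojlim H^1(K_j,T)$. Since $H^0(\Psi,\Tb)=0$, the module
\[ \bH=H^1(\Psi,\bT) \]
is free of rank four and its formation commutes with base change. The representation $\Ind_{K/\Q}\bT$ is symplectic self-dual, so $\bH$ has a perfect symmetric $\Lambda$-bilinear pairing.

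\subsubsection{$p$-adic $L$-functions and Heegner classes}
Embed $C=\Psi^\times/\Q_p^\times$ in $G=\PGL_2(\Q_p)$. Class field theory gives $C=\Delta\times\Gamma$, with $\Delta$ of order $p+1$ or $2$. Let $\Pi$ be the $f$-eigenspace in the integral completed cohomology attached to the quaternion algebra of discriminant $N^-$ (see \S\ref{ss-eig}). We define the module of \emph{test vectors} as the limit under trace maps
\[ \sS=\varprojlim_j\Pi^{\Delta\times\Gamma_j}. \]
It is free of rank two over $\Lambda$. For a finite order character $\chi$ of $\Gamma$, with values in a finite extension $\CO_\chi$ of $\CO$, the specialisation $\sS\otimes_\chi\CO_\chi$ is the $\chi$-eigenspace for $C$ in $\Pi\otimes\CO_\chi$ (Proposition~\ref{prop-S}).

Let $\Xi$ be the set of $\chi$ for which this plane contains a non-zero classical vector. By the theorem of Tunnell and Saito, $\Xi$ omits only finitely many $\chi$, and the classical vectors in the plane form a line. Let $\varphi_\chi$ be a primitive vector on that line.

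Evaluation at CM points gives a non-zero $\Lambda$-linear map
\[ \sL:\sS\to\Lambda\quad\text{(definite case)},\qquad \kappa:\sS\to H^1(K,\bT)\quad\text{(indefinite case)}. \]
Specialising at $\chi\in\Xi$, we obtain the toric period $\sL(\varphi_\chi)$, respectively the Heegner class $\kappa(\varphi_\chi)$. Thus a basis of $\sS$ gives two bounded $p$-adic $L$-functions. A combination of their values at $\chi$, with coefficients depending only on local data at $p$, is a square root of a normalised central $L$-value; see \eqref{eq-wald}.

\subsubsection{Local result}
\begin{thm}\label{thm-local}
There are a free $\Lambda$-module $\sS'$ of rank two and an isomorphism $\bH\cong\sS\otimes_\Lambda\sS'$ with the following properties.
\begin{enumerate}
\item For every primitive $\alpha\in\sS$, the submodule $\bH_\alpha=\alpha\otimes\sS'$ is Lagrangian. In particular, a basis $\alpha,\beta$ of $\sS$ gives a Lagrangian decomposition $\bH=\bH_\alpha\oplus\bH_\beta$.
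\item For every $\chi\in\Xi$ we have $\varphi_\chi\otimes\sS'=H^1_\rf(\Psi,T_\chi)$, where $T_\chi=\bT\otimes_\chi\CO_\chi$.
\end{enumerate}
\end{thm}

\subsubsection{Iwasawa main conjecture}
Let $S_\alpha\subset H^1(K,\bT)$ consist of the classes which are unramified outside $p$ and lie in $\bH_\alpha$ at $p$. Let $X_\alpha$ be the Pontryagin dual of the group of classes in $H^1(K_\infty,W)=H^1(K,\bT\otimes_\Lambda\Lambda^\vee)$ which are locally trivial outside $p$ and lie in $\bH_\alpha\otimes_\Lambda\Lambda^\vee$ at $p$. Our central result is the following.

\begin{thm}\label{thm-main}
The isomorphism in Theorem~\ref{thm-local} can be chosen so that the following holds for every primitive $\alpha\in\sS$.
\begin{enumerate}
\item In the definite case, $X_\alpha$ is the cokernel of an alternating matrix over $\Lambda$ whose Pfaffian is $\sL(\alpha)$ up to a unit. So $X_\alpha$ is torsion if and only if $\sL(\alpha)\ne0$, and then
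\[ \Ch_\Lambda(X_\alpha)=(\sL(\alpha))^2. \]
\item In the indefinite case, $X_\alpha$ has rank one if and only if $\kappa(\alpha)\neq0$. Then $S_\alpha$ is free of rank one, it contains $\kappa(\alpha)$, and
\[ \Ch_\Lambda(X_{\alpha,\mathrm{tor}})=\Ch_\Lambda\bigl(S_\alpha/\Lambda\kappa(\alpha)\bigr)^2. \]
\end{enumerate}
The non-vanishing condition fails for at most one $\alpha$ up to units.
\end{thm}

We do not claim that the isomorphism is unique. The set of the $\bH_\alpha$ is intrinsic, being one of the two families of Lagrangians in $\bH$. The next statement involves no choice.

\begin{cor}\label{cor-finite}
Let $\chi\in\Xi$, and let $\Sel(\chi)$ be the Bloch--Kato Selmer group of $T_\chi\otimes\Q_p/\Z_p$ over $K$.
\begin{enumerate}
\item In the definite case, $\Sel(\chi)$ is finite if and only if $L(f/K,\chi,1)\ne0$, and then
$\#\Sel(\chi)=\#\bigl(\CO_\chi/\sL(\varphi_\chi)\bigr)^2$.
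\item In the indefinite case, $\Sel(\chi)$ has corank one if and only if $L'(f/K,\chi,1)\neq0$, and then
$\#\bigl(\Sel(\chi)/\mathrm{div}\bigr)=\#\bigl(H^1_\rf(K,T_\chi)/\CO_\chi\kappa(\varphi_\chi)\bigr)^2$.
\end{enumerate}
\end{cor}

Plus/minus main conjectures at supersingular primes ramified in $K$ are a special case of Theorem~\ref{thm-main}; see Corollary~\ref{cor-signed}.

\begin{remark}
The proofs use two preprints. One is the local sign decomposition \cite{BKNO1}, recalled as Theorem~\ref{thm-sign}. The other is the work of Fouquet--Wan \cite{FW} on Kato's main conjecture, recalled as Theorem~\ref{thm-FW}. The latter is used once, for quadratic twists of forms of weight less than $p$ and level prime to $p$ (compare \cite{CLW}). It is the only reason for Assumption~\ref{ass}(3).
\end{remark}

\subsection{About the proofs}
We use the congruences of Bertolini--Darmon \cite{BD}, organised as in Howard's bipartite Euler systems \cite{Ho}, but at infinite level at $p$ and with no local condition there. Level raising at a set $n$ of auxiliary primes gives a linear form $\lambda_n$ on $\sS$ or a family of classes $\kappa_n$, according to parity. As in Sweeting \cite{Sw}, we pass to a limit over the auxiliary primes.

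The reciprocity laws between these objects hold up to units. We show that the units can be normalised to be the signs of a Clifford algebra. Global duality then forces the vector $(\lambda_n(\alpha))_n$ into a half-spin module of $\bH$, which has rank two. A primitive vector in that module determines a Lagrangian, and its coordinates are Pfaffians of matrices presenting the corresponding Selmer groups. (Skew presentations of Selmer groups go back to Mazur--Rubin \cite{MR}.) So the local condition and the main conjecture are obtained together, once $\alpha\mapsto(\lambda_n(\alpha))_n$ is known to be residually injective.

That this map is residually non-zero follows by the method of W.~Zhang \cite{Zh}, applied to a congruent form of small weight. This accounts for one of the two directions in $\sS$. For the other, we prove that the Tate pairing between the Kummer classes of two CM points is a \emph{symmetric} form on the residual test vectors. The local sign decomposition shows that this form has two isotropic lines, so it is either zero or non-degenerate. CM points of auxiliary conductor show that it can be non-zero.

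\subsection{Vistas}
We do not treat forms whose residual representation is reducible at $p$, nor general tame levels. We also leave open the arithmetic meaning of the second family of Lagrangians, $\sS\otimes\alpha'$ with $\alpha'\in\sS'$.

\subsection{Plan}
Section~\ref{s-CM} sets up the congruences at infinite level. Section~\ref{s-test} studies test vectors and defines the $p$-adic $L$-functions. Section~\ref{s-prim} proves primitivity. Section~\ref{s-MC} proves Theorems~\ref{thm-local} and~\ref{thm-main}, and Section~\ref{s-spec} treats specialisations.

\subsection*{Conventions}
An element of a free module over a local ring is \emph{primitive} if it is part of a basis. A \emph{Lagrangian} is a direct summand equal to its orthogonal complement. Pontryagin duals carry the action $(a\phi)(x)=\phi(ax)$. We fix a generator $\gamma$ of $\Gamma$, and put $t=\gamma-\gamma^{-1}$ and $\Lambda_k=\Lambda/(p^k,\gamma^{p^k}-1)$. We write $G_0=\PGL_2(\Z_p)$, and $\eta_p$ for the quadratic character of conductor $p$. We fix $w\in G\smallsetminus C$ normalising $C$, so that $w^2=1$ and $wt=-tw$.

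The stabilisers on our Shimura sets and curves have order prime to $p$, and disappear on a Galois cover of degree prime to $p$. We therefore treat these stacks as schemes.

\section{CM points and congruences}\label{s-CM}
This section describes the eigenspaces congruent to $f$ and the classes of CM points in them. Its main result is the reciprocity law of Proposition~\ref{prop-rec}.

\subsection{Set-up}
A prime $q\nmid pN$ is \emph{$k$-admissible} if it is inert in $K$, $q^2\not\equiv1\bmod p$, and the Frobenius at $q$ has eigenvalues $\epsilon,\epsilon q$ on $T/p^k$ for some sign $\epsilon$. It is \emph{admissible} if this holds on $\Tb$. With $R=\CO/p^k$ or $\F$ accordingly, we have $T\otimes R=R(1)\oplus R$ over $K_q$ and
\[ H^1(K_q,T\otimes R)=R\,\be_q\oplus R\,\bff_q. \]
Here $\be_q$ generates the \emph{ordinary} line $H^1(K_q,R(1))$, and $\bff_q$ generates the unramified line $H^1(K_q,R)$.

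We identify a finite set $n$ of admissible primes with its product, and write $\triangle$ for symmetric difference. Let $B_n$ be the quaternion algebra over $\Q$ of discriminant $N^-n$. Call $n$ definite or indefinite according as $B_n$ is. Fix embeddings $K\subset B_n$, and $K_\ell$-linear identifications $B_{n,\ell}=B_{1,\ell}$ for $\ell\nmid n$. Fix also Eichler orders of level $N^+$ which contain $\CO_K$ and correspond under these identifications. At $p$ we identify the order with $M_2(\Z_p)$.

For a compact open $U\subset G$, let $X_{n,U}$ be the Shimura set or curve for $B_n^\times/\Q^\times$, of level $U$ at $p$ and of the above Eichler level elsewhere. An element $g\in\widehat B_n^\times$ defines a CM point $[g]$. On the curves, $G_K$ acts on CM points by $[g]\mapsto[\fa g]$ with $\fa\in\widehat K^\times$, and we normalise the reciprocity map accordingly. If $g_p=1$, then $G_\Psi$ acts on $[g]$ through right translation by $C$. Since $p$ does not divide the class number,
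\[ K^\times\backslash\widehat K^\times/\widehat\Q^\times\textstyle\prod_{\ell\ne p}\CO_{K,\ell}^\times=\Gamma\times\CG, \]
with $\CG$ finite of order prime to $p$.

\subsection{Eigenspaces}\label{ss-eig}
Let $T_R$ be a deformation of $\Tb$, with cyclotomic determinant, to an Artinian local $\CO$-algebra $R$. It has \emph{level $n$} if it is unramified outside $pNn$ and is, at each $\ell\mid Nn$, an extension of $\mu$ by $\mu(1)$ with $\mu$ unramified and $\mu^2=1$. For such $T_R$, let $A_n(T_R)$ be the submodule of
\[ \varinjlim_U\{X_{n,U}\to R\}\quad(n\text{ definite}),\qquad
\varinjlim_U\Hom_{G_\Q}\bigl(H_1(X_{n,U,\overline\Q},\Z_p),T_R\bigr)\quad(n\text{ indefinite}) \]
on which the Hecke operators at good primes act by the Frobenius traces of $T_R$. It is a smooth representation of $G$. Put $\Pi=\varprojlim_kA_1(T/p^k)$. Its \emph{classical} vectors are those coming from a finite level $U$; they span the local component of $f$ at $p$. Let $\fm$ be the Hecke ideal of $\Tb$.

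We also need finite sets $\Sigma$ of Taylor--Wiles primes. These are primes $\ell\equiv1\bmod p$, not dividing $Nn$, at which $\Tb$ has distinct Frobenius eigenvalues. A subscript $\Sigma$ means that the level at $\ell\in\Sigma$ is the kernel of the maximal $p$-quotient of the Iwahori subgroup, and that deformations may ramify at $\Sigma$. Let $R_{n,\Sigma}$ be the universal deformation ring, with universal deformation $T^{\rm u}$.

Let $\Pb$ be the supersingular representation of $G$ attached to $\Tb|_{G_{\Q_p}}$. The $p$-adic local Langlands correspondence attaches to $T_R|_{G_{\Q_p}}$ a deformation $\Pi(T_R)$ of $\Pb$ with endomorphism ring $R$, and every deformation of $\Pb$ arises from a local Galois deformation \cite{Pa13}. Put
\[ \sigma(r,i)=\Sym^r\otimes{\det}^{-r/2}\otimes(\eta_p\circ\det)^i\qquad(0\le r\le p-1,\ r\text{ even},\ i\in\Z/2). \]
The $G_0$-socle of $\Pb$ consists of two Serre weights, $\sigma(r,i)$ and $\sigma(p-1-r,i+1)$. For either of them, $\Pb=(\ind_{G_0}^G\sigma)/\mathsf T$, where $\mathsf T$ is the standard Hecke operator. So we may fix a Serre weight of $\Pb$ of the form
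\begin{equation}\label{eq-sigma0}
\sigma_0=\sigma(r_0,i_0),\qquad r_0\le p-3,\qquad i_0=0\text{ unless }r_0=0.
\end{equation}
Let $\tilde\sigma_0$ be the lattice over $\CO$ given by the same formula.

\begin{thm}\label{thm-LG}\leavevmode
\begin{enumerate}
\item $A_{n,\Sigma}(T_R)\cong\Pi(T_R)^{\oplus2^{|\Sigma|}}$, functorially in $T_R$.
\item For a suitable $\Sigma$, every deformation of $\Pb$ to $R=\F[\varepsilon]/(\varepsilon^2)$ is $\Pi(T_R)$ for some $T_R$ of level $(n,\Sigma)$.
\item Let $\sigma$ be $\tilde\sigma_0$ or a Serre weight of $\Pb$. The $\fm$-part of the homology of $X_{n,\Sigma,G_0}$ with coefficients in $\sigma$ is $\fN$ in the definite case and $T^{\rm u}\otimes_{R_{n,\Sigma}}\fN$ in the indefinite case, with $\fN$ free of rank $2^{|\Sigma|}$ over a non-zero quotient of $R_{n,\Sigma}$. The Hecke correspondences away from $p$ generate $\End_{R_{n,\Sigma}}(\fN)$.
\end{enumerate}
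\end{thm}

\begin{proof}
This is local--global compatibility in the form of \cite{Em,CEG}. As we know no reference with exactly these levels, we recall the argument.

Let $R_p$ be the local deformation ring with cyclotomic determinant, and $P$ the projective envelope of $\Pb^\vee$. By \cite{Pa13}, $P$ is flat over $\End(P)=R_p$ and $\Pi(T_R)=\Hom_{R_p}(P,R)$. Moreover, $P\widehat\otimes_{R_p}-$ is an equivalence from compact $R_p$-modules onto the block of $\Pb^\vee$. Write $P(\sigma)=P\otimes_{\CO[\![G_0]\!]}\sigma$. By \cite{Pa15}, $P$ is projective over $\CO[\![G_0]\!]$, $P(\sigma)$ is cyclic for $\sigma$ as in (3), and $P(\tilde\sigma_0)=R_p/J$ is the corresponding twisted crystalline deformation ring.

Let $M$ be the $\fm$-part of completed homology in the definite case. In the indefinite case, write that $\fm$-part as $T^{\rm u}\otimes M$. Then $M$ is finite projective over $\CO[\![G_0]\!]$ since $\fm$ is not Eisenstein, and $M\ne0$ by level raising \cite{Ge}. Projectivity implies that the $G_0$-algebraic Hecke eigenvectors span a dense subspace of the dual Banach space. By classical local--global compatibility and \cite{BB}, they lie in sums of Banach representations attached to crystalline lifts of $\Tb$. Hence $M$ lies in the block of $\Pb^\vee$, and the action of $R_p$ through the centre of the block agrees with its action through $R_{n,\Sigma}$ (cf.~\cite[\S3.5]{Pan}). So $M=P\widehat\otimes_{R_p}\fM$ for a finite $R_{n,\Sigma}$-module $\fM$.

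The ring $R_p/J$ is formally smooth by Fontaine--Laffaille theory, and so are our local conditions at $\ell\mid Nn$. The Taylor--Wiles--Diamond method \cite{Di} therefore shows that the classical module $M(\tilde\sigma_0)=\fM/J\fM$ is free over $R_{n,\Sigma}/J$. Its rank is $2^{|\Sigma|}$ by multiplicity one. Since $M$ and $P$ are projective over $\CO[\![G_0]\!]$ and $P$ is flat, we have $\mathrm{Tor}_1^{R_p}(R_p/J,\fM)=0$. So the kernel of a surjection $R_{n,\Sigma}^{\oplus2^{|\Sigma|}}\to\fM$ vanishes modulo $J$, and hence vanishes. This proves (1) and the freeness in (3).

On $\fN/\fm\fN$, the operator $U_\ell$ for $\ell\in\Sigma$ satisfies a quadratic polynomial with distinct roots, and the Atkin--Lehner involution at $\ell$ interchanges its two eigenspaces. So these operators generate the full matrix algebra, and Nakayama's lemma completes the proof of (3).

For (2), choose $\Sigma$ in the usual way so that $H^1(\Z[1/pNn],\mathrm{ad}^0\,\Tb(1))$ injects into the local cohomology at $\Sigma$. By Poitou--Tate duality, the tangent space of $R_{n,\Sigma}$ then surjects onto that of $R_p$.
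\end{proof}

\subsection{Classes of CM points}
Let $m$ be indefinite. The geometric $H^0$ of $X_{m,U}$ vanishes at $\fm$. So an element $v\in A_m(T_R)^U$ lifts uniquely to $H^1(X_{m,U},T_R)_\fm$, and a point $x\in X_{m,U}(L)$ gives a class
\[ x^*v\in H^1(L,T_R). \]
Up to sign, it is the image under $v$ of the Kummer class of the $\fm$-component of the divisor $x$. These classes are compatible with change of level, and corestriction corresponds to the trace of $v$.

\begin{prop}\label{prop-rec}
Let $T_R$ be $T/p^k$ or $\Tb$. Let $m$ be indefinite and $n=m\triangle q$, where $q$ and the primes in $m$ are $k$-admissible or admissible accordingly.
\begin{enumerate}
\item The classes $x^*v$ are unramified outside $pm$.
\item There are a $G$-isomorphism $\iota:A_m(T_R)\to A_n(T_R)$ and $\fa_0\in\widehat K^\times$ such that, whenever $g_q=1$,
\[ \loc_q([g]^*v)=\iota(v)([\fa_0g])\cdot\begin{cases}\be_q&\text{if }q\in m,\\ \bff_q&\text{if }q\notin m.\end{cases} \]
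\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\ell\nmid pm$. The inertia coinvariants at $\ell$ of $H_1(X_{m,U,\overline\Q},\CO)_\fm$ are torsion-free. For $\ell\mid N$ this holds because a generator of tame inertia acts on $T^{\rm u}$ by a conjugate of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. By weights, their twist by $-1$ has no invariants under a power of Frobenius. So every class with these coefficients is unramified at $\ell$.

(2) These are the two reciprocity laws of \cite{BD}, at arbitrary level at $p$. Write $X=X_{m,U}$ with $U$ small. Over $K_q$, write $v=(v_1,v_0)$ according to $T_R=R(1)\oplus R$. The points $[g]$ with $g_q=1$ are rational over $K_q$.

Suppose that $q\notin m$. The supersingular points of $X$ modulo $q$ are rational over $\F_{q^2}$ and form the set $X_{n,U}$. Let $\iota(v)$ be the restriction of $v_0$ to these points, a function with values in $H^1(\F_{q^2},R)=R$. Then $\loc_q(x^*v)$ is the value of $\iota(v)$ at the reduction of $x$. If $\iota(v)=0$, then $v_0$ is geometrically trivial. This is the usual consequence of Ihara's lemma (see \cite[\S9]{BD} and \cite[\S4]{LT}), and Ihara's lemma holds at $\fm$ for any level at $p$ by \cite[Thm.~1.1]{MS}.

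Suppose that $q\in m$. By Cerednik--Drinfeld, $X$ has a regular semistable model over $\CO_{K_q}$ with rational nodes and with components $\mathbb P^1$. The components are indexed by two copies of $X_{n,U}$, which the Frobenius of $\Q_q$ interchanges. Our CM points reduce to smooth points on one of the copies. Let $\iota(v)$ be the residue of $v_1$ along the components in that copy. Then $x^*v_1$ is the Kummer class of $q$ multiplied by the value of $\iota(v)$ at the reduction of $x$.

The class $v_0$ has no residues, since $q^2\not\equiv1$. Its restriction to a component is then a constant in $H^1(\F_{q^2},R)$, and adjacent components have the same constant. So $x\mapsto x^*v_0$ is a function on $\pi_0(X)$, and it vanishes because $\fm$ is not Eisenstein.

If $\iota(v)=0$, then all residues of $v_1$ vanish, because $v$ is defined over $\Q$. The geometric class of $v_1$ then lies in the cohomology of the dual graph with coefficients in $R(1)$. This has no Frobenius invariants, so $v_1$ is geometrically trivial.

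In both cases, $\iota(v)=0$ forces the image of the homomorphism $v$ into a rank one summand of $T_R$. Since $\Tb$ is irreducible, $v=0$. So $\iota$ is injective, and it is an isomorphism by Theorem~\ref{thm-LG}(1).

Finally, in both cases the reduction of CM points is induced by an isomorphism $\widehat B_m\cong\widehat B_n$ away from $q$ which is the identity on $\widehat K$. By Skolem--Noether it differs from our fixed identification by conjugation by some $\fa_0\in\widehat K^\times$. After right translation by $\fa_0$, the map $\iota$ is $G$-equivariant and the reduction map is $[g]\mapsto[\fa_0g]$.
\end{proof}

\subsection{Frobenius elements}\label{ss-cheb}
For each sign $\epsilon$ there is $\tau\in G_\Q\smallsetminus G_K$ acting on $T$ by $\epsilon\,\mathrm{diag}(1,a)$, with $a\in\Z_p^\times$ and $a^2\not\equiv1\bmod p$. This is clear if $K\not\subset\Q(T)$. Otherwise $K=\Q(\sqrt{-p})$ with $p\geq7$, and we take for $a$ a non-residue other than $-1$.

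Let $R$ be an Artinian quotient of a finite extension of $\CO$, and let $\psi:G_K\to R^\times$ be a character of a ring class field $K'$. Put $G'=G_{K'(T\otimes R)}$. For $c\in H^1(K,T\otimes R(\psi))$, let $c_1$ be the first coordinate of a cocycle representing $c$. For $u\in G'$ put
\[ \ev_u(c)=c_1((\tau u)^2)=c_1(\tau^2)+c^{\lin}(u),\qquad c^{\lin}(u)=c_1(u)+c_1(\tau^{-1}u\tau). \]
Given finitely many classes $c$, Chebotarev's theorem provides infinitely many primes $q$, admissible for $T\otimes R$, with $\loc_q(c)=\ev_u(c)\,\bff_q$.

\begin{lem}\label{lem-cheb}\leavevmode
\begin{enumerate}
\item The homomorphism $c_1|_{G'}$ has the same annihilator in $R$ as $c$.
\item If $\psi=1$ and complex conjugation acts on $c$ by $\epsilon$, then $c^{\lin}=2c_1$.
\item If $h\in G_K$ acts trivially on $T$, then $u\mapsto huh^{-1}$ multiplies the two terms of $c^{\lin}$ by $\psi(h)$ and $\psi(h)^{-1}$ respectively.
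\end{enumerate}
\end{lem}
\begin{proof}
The group $\SL_2(\Z_p)$ is perfect, so it lies in the image of $G_{K'}$. It contains $-1$, so restriction to $G'$ is injective. It also stabilises $c(G')$ and interchanges the two coordinates up to sign. This gives (1). Parts (2) and (3) follow from the cocycle relation.
\end{proof}

\section{Test vectors and $p$-adic $L$-functions}\label{s-test}
In this section we determine the structure of $\sS$ and define the associated periods and classes. The main result is Proposition~\ref{prop-S}.

\subsection{Restriction to the torus}
The restriction of $\Pb$ to a non-split torus was studied by Morra \cite{Mo}. We need explicit generators, so we give a direct argument. If $p$ is inert, let $\sigma=\sigma(r,i)$ be the Serre weight of $\Pb$ with $i=1$; then $\sigma^\Delta=0$. If $p$ is ramified, let $\sigma$ be a Serre weight of $\Pb$ with $r>0$. Put $I=\ind_{G_0}^G\sigma$.

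\begin{lem}\label{lem-tree}
Multiplication by $t$ is surjective on $\Pb^\Delta$. There are $y_0,y_1\in I^\Delta$ with
\[ t^{r+1}y_0=0,\qquad \mathsf Ty_0=ty_1, \]
such that the images of $t^ry_0$ and $y_1$ form a basis of $\Pb^C$. They are eigenvectors for $w$ with opposite eigenvalues.
\end{lem}
\begin{proof}
Write $I=\bigoplus_x\sigma_x$, the sum being over the vertices of the Bruhat--Tits tree. For adjacent $x,x'$, let $N_{xx'}$ be the unipotent subgroup fixing $x'$ in the reductive quotient at $x$. The component $\sigma_x\to\sigma_{x'}$ of $\mathsf T$ maps the line of $N_{xx'}$-coinvariants isomorphically onto the line of $N_{x'x}$-invariants. For distinct neighbours $x',x''$ of $x$, the $N_{xx''}$-invariant line of $\sigma_x$ maps onto the $N_{xx'}$-coinvariants.

The torus $C$ fixes a vertex if $p$ is inert, and the midpoint of an edge if $p$ is ramified. Say that $x$ has level $j\geq0$ if its distance from this point is $j+1$, respectively $j+\frac12$. The fixed vertex contributes nothing to $I^\Delta$. The group $C$ is transitive on level $j$, with stabiliser $\Gamma_j$. This stabiliser acts on $\sigma_x$ through the full unipotent group of the inward edge, hence by a single Jordan block. Therefore
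\[ I^\Delta=\bigoplus_{j\ge0}I_j,\qquad I_j\cong\F[t]/(t^{(r+1)p^j}). \]

By the description of $\mathsf T$, its component $I_j\to I_{j+1}$ is non-zero on the socle, and its component $I_{j+1}\to I_j$ is surjective. For reasons of length, the former has image in $tI_{j+1}$. The only other component is a map $I_0\to I_0$ in the ramified case. It has rank one, so its image lies in $tI_0$ because $r>0$.

It follows that $\mathsf T$ is injective on $I^\Delta[t]$, with cokernel $I_0[t]$. It is surjective on $I^\Delta/t$, with kernel $I_0/t$. The snake lemma gives $\Pb^\Delta/t=0$ and an exact sequence
\[ 0\to I_0[t]\to\Pb^C\to I_0/t\to0. \]
Take for $y_0$ a generator of $I_0$ which is a $w$-eigenvector. Take for $y_1$ a solution of $\mathsf Ty_0=ty_1$ with the opposite eigenvalue. Since $r$ is even, $t^ry_0$ has the same eigenvalue as $y_0$.
\end{proof}

Let $\alpha_+$ and $\alpha_-$ be generators of the two eigenlines of $w$ in $\Pb^C$.

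\begin{prop}\label{prop-S}
The $\Lambda$-module $\sS$ is free of rank two. For a $\Lambda$-module $Y$ which is finite over $\CO$,
\[ \sS\otimes_\Lambda Y=\{v\in\Pi^\Delta\otimes_\CO Y:(\gamma\otimes1)v=(1\otimes\gamma)v\}. \]
In particular $\sS\otimes_\Lambda\F=\Pb^C$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm-LG}, $\Pi$ is $\CO$-flat with reduction $\Pb$. The compact module $D=\Hom_\CO(\Pi^\Delta,\CO)$ is $\CO$-flat, and $D/\varpi$ is free of rank two over $\F[\![t]\!]$ by Lemma~\ref{lem-tree}. So $D$ is free of rank two over $\Lambda$. The right-hand side is $\Hom_\Lambda(D,Y)$, and $\sS=\Hom_\Lambda(D,\Lambda)$.
\end{proof}

\subsection{Periods and classes}
For each set $n$ of $k$-admissible primes, fix an isomorphism $\Pi/p^k\cong A_n(T/p^k)$, taking the identity for $n=1$. It is unique up to a unit.

\begin{defn}
For $\alpha=(v_j)_j\in\sS$, $n$ definite and $m$ indefinite, put
\begin{align*}
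\lambda_n(\alpha)&=\sum_{\delta\in\Gamma/\Gamma_k}\ \sum_{\fa\in\CG}v_k([\fa\delta])\,\delta^{-1}\in\Lambda_k,\\
\kappa_m(\alpha)&=\sum_{\fa\in\CG}[\fa]^*v_k\in H^1(K_k,T/p^k)=H^1(K,\bT\otimes\Lambda_k).
\end{align*}
These maps are $\Lambda$-linear. The limits over $k$ of $\lambda_1$ and $\kappa_1$ are the maps $\sL$ and $\kappa$ of the introduction.
\end{defn}

Admissible primes split completely in $K_\infty/K$. So Proposition~\ref{prop-rec} gives units $c(m,q)\in\Lambda_k^\times$, independent of $\alpha$, such that
\begin{equation}\label{eq-rec}
\loc_q\kappa_m(\alpha)=c(m,q)\,\lambda_{m\triangle q}(\alpha)\cdot\begin{cases}\be_q&\text{if }q\in m,\\ \bff_q&\text{if }q\notin m.\end{cases}
\end{equation}

For $\chi\in\Xi$, the value $\sL(\varphi_\chi)$ is the toric period of the classical form $\varphi_\chi$. The local integral at $p$ in Waldspurger's formula \cite[Thm.~1.4]{YZZ} is a volume, and so
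\begin{equation}\label{eq-wald}
\sL(\varphi_\chi)\,\sL(\varphi_{\chi^{-1}})=\frac{L^{(p)}(f/K,\chi,1)}{\Omega}\,\langle\varphi_\chi,\varphi_{\chi^{-1}}\rangle.
\end{equation}
Here $\langle\ ,\ \rangle$ is the Petersson pairing, and $\Omega\neq0$ does not depend on $\chi$. Likewise, $\kappa(\varphi_\chi)\ne0$ if and only if $L'(f/K,\chi,1)\ne0$, by \cite[Thm.~1.2]{YZZ}. By Cornut--Vatsal \cite[Thms.~4.1 and 5.10]{CV},
\begin{equation}\label{eq-CV}
\sL(\varphi_\chi),\text{ respectively }\kappa(\varphi_\chi),\text{ is non-zero for infinitely many }\chi\in\Xi.
\end{equation}

\begin{lem}\label{lem-BK}
For $\chi\in\Xi$ there is an integer $e$, independent of $k$ and $m$, such that $p^e\loc_p\kappa_m(\varphi_\chi)$ lies in the image of $H^1_\rf(\Psi,T_\chi)$ in $H^1(\Psi,T_\chi/p^k)$ whenever $\chi^{p^k}=1$.
\end{lem}
\begin{proof}
Let $U$ fix $\varphi_\chi$. Only finitely many inertial types occur at level $U$, and no form in the $\fm$-part is special at $p$ since $\Tb|_{G_{\Q_p}}$ is irreducible. So there is a finite extension $L/\Psi$, independent of $m$, over which $T$ and $H_1(X_{m,U,\overline\Q},\CO)_\fm$ are Tate modules of connected $p$-divisible groups over $\CO_L$. Enlarge $L$ so that $\chi$ is trivial on $G_L$ and our CM points are $L$-rational.

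By \cite[Thm.~1]{VZ}, there is $e'$ depending only on $L$ such that $p^{e'}$ times any homomorphism between generic fibres of finite flat $p$-groups over $\CO_L$ extends over $\CO_L$. Apply this to $\varphi_\chi:H_1(X_{m,U,\overline\Q},\CO)_\fm/p^k\to T\otimes\CO_\chi/p^k$. Kummer classes are flat, and for a connected $p$-divisible group the flat classes modulo $p^k$ are the reductions of classes in $H^1_\rf$. This proves the assertion over $L$. Now take the corestriction to $\Psi$.
\end{proof}

\section{Primitivity}\label{s-prim}
In this section $\lambda_n$ and $\kappa_m$ denote the residual maps on $\Pb^C$, which are defined for all sets of admissible primes. Proposition~\ref{prop-Kato} gives a criterion for $\lambda_n\neq0$. The main result, Theorem~\ref{thm-inj}, upgrades this to an injectivity statement.

\subsection{Kummer classes at $p$}
We first recall the local sign decomposition.

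\begin{thm}[{\cite[Thm.~1.3]{BKNO1}}]\label{thm-sign}
Let $T'$ be a rank two symplectic self-dual representation of $G_{\Q_p}$ over $\CO$ or $\F$, whose residual representation has no invariants. There is a decomposition $H^1(\Q_p,T')=H^1_+\oplus H^1_-$ into Lagrangians, compatible with base change. If $T'$ is de Rham, then $H^1_\rf=H^1_{-\hat\varepsilon}$. Here $\hat\varepsilon$ is the $\varepsilon$-constant of $T'$ multiplied by a sign depending only on its Hodge--Tate weights.
\end{thm}

Let $m\ne1$ be indefinite. In this subsection $x$ and $x'$ are CM points $[g]$ on $X_m$ with $g_p=1$. For $v\in\Pb^C=A_m(\Tb)^C$ we then have $x^*v\in H^1(\Psi,\Tb)$.

\begin{prop}\label{prop-Lpm}
There are complementary Lagrangians $L_+,L_-$ in $H^1(\Psi,\Tb)$ for the cup product, independent of $m$ and $x$, such that $x^*\alpha_\pm\in L_\pm$.
\end{prop}
\begin{proof}
Choose $U\supset C$ which is normalised by $w$ and fixes $\alpha_\pm$. The $\pm$-eigenspace of $w$ in $H_1(X_{m,U,\overline\Q},\CO)_\fm$ is non-zero and torsion-free. After enlarging $\CO$, it therefore admits a Hecke and Galois equivariant surjection $v$ onto the lattice $T_h$ of a weight two newform $h$. The reduction of $v$ is a non-zero multiple of $\alpha_\pm$, and
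\[ x^*v\in H^1_\rf(\Psi,T_h)=H^1_\rf(\Q_p,T_h)\oplus H^1_\rf(\Q_p,T_h\otimes\eta_K). \]
The local component of $h$ at $p$ has a $C$-fixed vector on which $w$ acts by $\pm1$. By Prasad \cite[Thm.~4]{Pr} this sign is $\varepsilon_p(h)$, and by Tunnell--Saito $\varepsilon_p(h\otimes\eta_K)=\eta_{K,p}(-1)\varepsilon_p(h)$. So both $\varepsilon$-constants depend only on the sign $\pm$, and both change with it. Apply Theorem~\ref{thm-sign} to the two summands.
\end{proof}

\begin{prop}\label{prop-sym}
The bilinear form $b(v,v')=x^*v\cup x'^*v'\in H^2(\Psi,\F(1))=\F$ on $\Pb^C$ is symmetric.
\end{prop}
\begin{proof}
\emph{Step 1: a deformation.} Let $I$ be as in Lemma~\ref{lem-tree}. Then $\Pi_\varepsilon=I/\mathsf T^2$ is a deformation of $\Pb$ to $\F[\varepsilon]$, with $\varepsilon=\mathsf T$. Choose $\Sigma$ and $T_\varepsilon$ for it as in Theorem~\ref{thm-LG}(2), and lift $x,x'$ to level $\Sigma$. By Theorem~\ref{thm-LG}(1), the pull-back $\Pb=A_m(\Tb)\to A_{m,\Sigma}(\Tb)$ lifts to a map $\Pi_\varepsilon\to A_{m,\Sigma}(T_\varepsilon)$.

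As in Proposition~\ref{prop-S}, the test vectors of $\Pi_\varepsilon$ form a free module $\sS_\varepsilon$ of rank two over $\F[\varepsilon][\![t]\!]$. We have $\sS_\varepsilon/t^e=\Pi_\varepsilon^\Delta[t^e]$, and the reduction maps correspond to multiplication by $t$. The cup product of the local Iwasawa classes at $x$ and $x'$ is a pairing
\[ \tilde b:\sS_\varepsilon\times\sS_\varepsilon\to\F[\varepsilon][\![t]\!]. \]
It lifts $b$, is linear in the first variable, and is semilinear for $t\mapsto-t$ in the second.

\emph{Step 2: if $z,z'\in\sS_\varepsilon/t^e$ lie in the image of $I^\Delta[t^e]$, then $\tilde b(z,z')\equiv0\bmod t^e$.}
Let $X$ be the proper curve $X_{m,\Sigma,G_0}$ over $\Psi$. Put $Y=\F[t]/(t^e)$, regarded as a $G_\Psi$-module through $\Gamma$. Let $\mathcal F$ be the self-dual local system $\sigma\otimes Y$ on $X$.

An element $\sum[g,s_g]\in I$ defines a zero-cycle $\sum(xg,s_g)$ with coefficients in $\sigma$, and $G_\Psi$ acts on these cycles through $C$. So an element of $I^\Delta[t^e]=(I\otimes Y)^C$ defines a section of $\mathcal F$ over a finite set of closed points of $X$. Its Gysin class has an $\fm$-component
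\[ a\in H^2(X,\mathcal F(1))_\fm=H^1(\Psi,T^{\rm u}\otimes\fN\otimes Y), \]
with $\fN$ as in Theorem~\ref{thm-LG}(3). The map $I\to A_{m,\Sigma}(T_\varepsilon)$ corresponds to an $R_{m,\Sigma}$-linear map $\theta:\fN\to\F[\varepsilon]$. The Gysin map is adjoint to pull-back, so $x^*z=\pm\theta(a)$. In the same way $x'^*z'=\pm\theta(a')$.

Any two Gysin classes of closed points have cup product zero in $H^4(X,\F(2))$. For distinct points the supports are disjoint. For equal points, the self-intersection formula involves the Chern class of a line bundle on the spectrum of a field, which vanishes. On $\fm$-parts, this cup product is up to sign the local Tate pairing. The Poincar\'e pairing on $T^{\rm u}\otimes\fN$ is the product of the determinant with a perfect pairing $\beta:\fN\otimes_{R_{m,\Sigma}}\fN\to\F$.

The span of all Gysin classes is stable under $t$ and under the Hecke correspondences, which generate $\End(\fN)$. So each coefficient in $t$ of
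\[ a\cup a'\in(\fN\otimes_{R_{m,\Sigma}}\fN)\otimes Y \]
is killed by all the forms $\beta(\phi\,\cdot\,,\cdot\,)$ with $\phi\in\End(\fN)$. As $\beta$ is perfect, these are all the linear forms on $\fN\otimes_{R_{m,\Sigma}}\fN$. Hence $a\cup a'=0$, and we apply $\theta\otimes\theta$.

\emph{Step 3.} In Lemma~\ref{lem-tree}, $y_0$ is killed by $t^{r+1}$ and $y_1$ by $t^{r+2}$. Lift their images in $\sS_\varepsilon/t^{r+1}$ and $\sS_\varepsilon/t^{r+2}$ to $z_0,z_1\in\sS_\varepsilon$. The relation $ty_1=\mathsf Ty_0$ gives
\[ z_1=\varepsilon z_0+t^{r+1}z_2 \]
for some $z_2$. Modulo $(\varepsilon,t)$, the pair $z_0,z_2$ is the basis $t^ry_0,y_1$ of $\Pb^C$. Since $r+1$ is odd and $\varepsilon^2=0$, Step 2 yields
\[ 0\equiv\tilde b(z_1,z_1)\equiv\varepsilon\,t^{r+1}\bigl(\tilde b(z_2,z_0)-\tilde b(z_0,z_2)\bigr)\bmod t^{r+2}. \]
So $b(z_2,z_0)=b(z_0,z_2)$.
\end{proof}

\subsection{From one test vector to two}
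\begin{thm}\label{thm-inj}
Let $n$ be definite, and suppose that $\lambda_n\ne0$ on $\Pb^C$. Then $\kappa_{nq}$ is injective on $\Pb^C$ for infinitely many admissible primes $q$.
\end{thm}
\begin{proof}
The argument is symmetric in the two signs, so suppose that $\lambda_n(\alpha_+)\neq0$. We may enlarge $\F$.

\emph{Step 1: a twist.} Fix an odd inert prime $\ell\nmid pNn$ with $\ell\not\equiv-1\bmod p$. For $g\in B_{n,\ell}^\times$, the group $\widehat K^\times$ acts on the orbit of $[g]$ modulo $C$ through a ring class group $\CG_g$. This group has order prime to $p$, and the image of $\Psi^\times$ in it is trivial. For a character $\psi$ of $\CG_g$ and $v\in\Pb^C$, put
\[ \lambda^\psi_n(v)=\sum_{\fa\in\CG_g}\psi(\fa)v([\fa g]),\qquad
\kappa^\psi_{nq}(v)=\sum_{\fa\in\CG_g}\psi(\fa)[\fa g]^*v\in H^1(K,\Tb\otimes\psi). \]
We claim that $\lambda_n^\psi(\alpha_-)\ne0$ for some $g$ and some $\psi$ which is wildly ramified at $\ell$.

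Suppose not. Then every function $\fa\mapsto\alpha_-([\fa g])$ is invariant under $1+\ell\CO_{K,\ell}$. Consider the $\ell$-isogeny graph on $X_{n,U}$, for a small $U$ fixing $\alpha_-$. The invariance says that $\alpha_-$ is constant on the endpoints of the non-backtracking walks from $[\fa]$ of given length and first edge. In a finite regular graph of degree at least three, long walks of this kind reach all vertices of the connected component allowed by parity. By strong approximation, the parity classes are the fibres of the reduced norm. Since $\ell$ is inert, the points $[\fa]$ meet all components. So $\alpha_-$ factors through the reduced norm, which contradicts the irreducibility of $\Tb$. Fix $g$ and $\psi$ as claimed.

\emph{Step 2: duality.} Let $Z\subset H^1(K,\Tb)$ and $Z'\subset H^1(K,\Tb\otimes\psi^{-1})$ consist of the classes which are ordinary at $n$ and unramified outside $pn$. Both have dimension at least two, by the Greenberg--Wiles formula. Put
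\[ a_q=\loc_p\kappa_{nq}(\alpha_+)\in L_+,\qquad a'_q=\loc_p\kappa^\psi_{nq}(\alpha_-)\in L_-. \]
By global duality and Proposition~\ref{prop-rec}, pairing with $a_q$ is a non-zero multiple of the linear form $\loc_q$ on $Z$. Likewise, pairing with $a'_q$ is a non-zero multiple of $\loc_q$ on $Z'$.

Take $h$ in the wild inertia group at $\ell$ with $\psi(h)^2\ne1$. By Lemma~\ref{lem-cheb}, each non-zero class of $Z$ or $Z'$ has non-zero localisation at some admissible $q$. Hence the maps $Z\to\Hom(L_+,\F)$ and $Z'\to\Hom(L_-,\F)$ are injective, and so they are bijective. Up to non-zero scalars, $a_q$ and $a_q'$ are therefore determined by the forms $\loc_q$ on $Z$ and $Z'$.

\emph{Step 3: choice of $q$.} Choose $\tau$ and $u_0$ as in \S\ref{ss-cheb} with $\ev_{u_0}\ne0$ on $Z$. Replacing $u_0$ by $u_0huh^{-1}u^{-1}$, for $u\in G'$, does not change this form on $Z$. By parts (1) and (3) of Lemma~\ref{lem-cheb}, the resulting forms on $Z'$ have no common non-zero kernel. So we may vary $q$ in such a way that $a_q$ spans a fixed line while the $a'_q$ span $L_-$. As $L_+$ and $L_-$ are in perfect duality, $a_q\cup a_q'\neq0$ for infinitely many $q$.

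For such $q$, put $b(v,v')=\loc_p\kappa_{nq}(v)\cup\loc_p\kappa^\psi_{nq}(v')$. This form is symmetric by Proposition~\ref{prop-sym}. We have $b(\alpha_\pm,\alpha_\pm)=0$ by Proposition~\ref{prop-Lpm}, and $b(\alpha_+,\alpha_-)\ne0$. So $b$ is non-degenerate, and $\kappa_{nq}$ is injective.
\end{proof}

\subsection{Non-vanishing of a period}
Let $r=r_0$ and $i_0$ be as in \eqref{eq-sigma0}, and put $j=r/2$. Put $\eta_1=\eta_p^{i_0}$ and $\eta_2=\eta_1\eta_K$, of conductors $D_1$ and $D_2$. By Theorem~\ref{thm-LG}(3), for each $n$ there is a newform $g\in S_{r+2}(\Gamma_0(Nn))$ whose self-dual lattice $T_g$ satisfies $T_g\otimes\eta_1\equiv\Tb$. Enlarge $\CO$ to contain its coefficients, and put $T_i=T_g\otimes\eta_i$.

The $\varepsilon$-constants of $T_1$ and $T_2$ at $p$ do not depend on $g$, since $T_g$ is crystalline. By Theorem~\ref{thm-sign}, the reduction of $H^1_\rf(\Psi,T_1)$ is therefore a Lagrangian $L_0\subset\bH\otimes\F$ independent of $n$ and $g$.

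\begin{thm}[{\cite[Thms.~1.1 and 1.7]{FW}}]\label{thm-FW}
Let $g'$ be a newform of weight $r+2\geq2$ and trivial character, whose residual representation is absolutely irreducible on $G_{\Q_p}$. Suppose that some $\ell\neq p$ exactly divides the level, that the residual representation is ramified at $\ell$, and that $a_\ell(g')=-\ell^{r/2}$. Then Kato's main conjecture \cite[Conj.~12.10]{Ka} holds for $g'$.
\end{thm}

By Assumption~\ref{ass}(3), this applies to $g\otimes\eta_1$ and $g\otimes\eta_2$. Let $\nu$ generate $\Fil^0$ of the Fontaine--Laffaille lattice of $T_g$.

\begin{lem}\label{lem-exp}
If $p\nmid D_i$, then $\exp^*H^1(\Q_p,T_i)$ is generated by $L_p(g,\eta_i,j+1)^{-1}\nu$, where $L_p$ is the Euler factor at $p$. If $p\mid D_i$, then it contains $p^{-(r+1)/2}\nu$. Both statements hold up to units of $\overline\Z_p$.
\end{lem}
\begin{proof}
The first statement is dual to \cite[Thm.~4.1]{BK}. For the second, we may absorb an unramified twist into $T_g$ and suppose that $\eta_i=\eta_p$.

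Let $\mathbf N$ be the Wach module over $\CO[\![X]\!]$ of $T_g(j)$, which has Hodge--Tate weights $0$ and $r+1$. By \cite[\S V.2]{Be04}, $\mathbf N/X\mathbf N$ is the Fontaine--Laffaille lattice, and $\nu$ lifts to an element $\tilde\nu\in\mathbf N$ with $\varphi(\tilde\nu)\in\mathbf N$. We may take $\tilde\nu$ invariant under $\mu_{p-1}\subset\Z_p^\times$. Let $\omega$ be the Teichm\"uller character, and let $x$ be the $\omega^{j+(p-1)/2}$-component of $(1+X)\varphi(\tilde\nu)$.

Only the characters $1,\omega,\dots,\omega^r$ occur in $\mathbf N/X^{r+1}\mathbf N$, and $r<j+(p-1)/2<p-1$. So $x\in X^{r+1}\mathbf N$. This submodule is $\varphi$-stable, and $\varphi$ is topologically nilpotent on it because $g$ is not ordinary. Hence $y=\sum_{i\ge0}\varphi^i(x)$ converges to an element of $\mathbf N^{\psi=1}$, that is, to a local Iwasawa class.

Twist this class by $-j$ and project it to $H^1(\Q_p(\zeta_p),T_g)$. By \cite[Thm.~II.6]{Be03}, its dual exponential is $p^{-1}$ times the coefficient of $\mathbf t^j$ in $\varphi^{-1}y=\varphi^{-1}x+y$, where $\mathbf t=\log(1+X)$. The term $y$ is defined over $\Q_p$, so it does not contribute to the $\eta_p$-component. We have
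\[ \varphi^{-1}\bigl((1+X)\varphi(\tilde\nu)\bigr)=\zeta_p\exp(\mathbf t/p)\,\tilde\nu,\qquad\tilde\nu\equiv\nu\bmod\mathbf t^{p-1}. \]
So the $\eta_p$-component is $p^{-j-1}\nu/j!$ multiplied by the quadratic Gauss sum and by $(p-1)^{-1}$.
\end{proof}

\begin{prop}\label{prop-Kato}
Suppose that no non-zero class in $H^1(K,\Tb)$ is unramified outside $pn$, ordinary at $n$, and in $L_0$ at $p$. Then $n$ is definite and $\lambda_n\ne0$ on $\Pb^C$.
\end{prop}
\begin{proof}
We follow \cite[\S\S6--7]{Zh}. The hypothesis says that the Bloch--Kato Selmer groups of $T_1\otimes\Q_p/\Z_p$ and $T_2\otimes\Q_p/\Z_p$ over $\Q$ vanish.

Let $z_i\in H^1(\Z[1/p],T_i)$ be Kato's element. We apply Theorem~\ref{thm-FW} and the descent in \cite[\S\S14.14--14.16]{Ka}. It follows that $z_i$ has finite index in $H^1(\Q_p,T_i)/H^1_\rf$. This index is the order of the Selmer group of $T_i\otimes\Q_p/\Z_p$ defined by unramified conditions outside $p$.

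For $q\in n$, let $t_g(q)$ be the largest integer $e$ such that $T_g/\varpi^e$ is unramified at $q$. The group $H^1_{\rm ur}(K_v,T_1\otimes\Q_p/\Z_p)$ has length $t_g(q)$ for $v=q\in n$, and vanishes at the other places $v\nmid p$. So the lengths of the two indices add up to at most $\sum_{q\in n}t_g(q)$.

Choose $T_g$ to be the $g$-isotypic sublattice of the cohomology of the modular curve, with canonical periods $\Omega_g^\pm$. Then we may take $\nu=g$, and $(g,g)/\Omega^+_g\Omega_g^-$ generates the congruence ideal $\eta_g(Nn)$; see \cite{DFG}. The characters $\eta_1$ and $\eta_2$ have opposite parity. Kato's reciprocity law \cite[Thm.~12.5]{Ka} and Lemma~\ref{lem-exp} now show that
\[ \mathcal L=(D_1D_2)^{(r+1)/2}\,\frac{L(g,\eta_1,j+1)\,L(g,\eta_2,j+1)}{\pi^{r+2}\,(g,g)} \]
is non-zero, and that $\ord_\varpi(\mathcal L\cdot\eta_g(Nn))\le\sum_{q\in n}t_g(q)$. The product of the two root numbers is therefore $+1$, and so $n$ is definite.

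Let $\eta_g^{\rm new}$ be the congruence ideal of $g$ among the $N^-n$-new forms. By Kim--Ota \cite[Thm.~1.1]{KO},
\[ \ord_\varpi\eta_g(Nn)=\ord_\varpi\eta^{\rm new}_g+\sum_{q\in n}t_g(q). \]
Their hypotheses hold: the weight is at most $p-1$, the residual image is large, and $\Tb$ is ramified at every prime $\equiv\pm1\bmod p$ dividing $N^-n$. Hence $\ord_\varpi(\mathcal L\cdot\eta_g^{\rm new})\le0$.

Let $\phi$ be the primitive $\tilde\sigma_0$-valued eigenform on $X_{n,G_0}$ attached to $g\otimes\eta_1$. By the freeness in Theorem~\ref{thm-LG}(3) and self-duality, $\langle\phi,\phi\rangle$ generates $\eta_g^{\rm new}$. The $j$-th power of the trace zero element $\sqrt{D_K}\in B_n$ defines an integral vector of $\Sym^r\otimes\det^{-j}$. This vector is fixed by $C$, and its norm is $D_K^{j}$ up to a unit. Pair $\phi$ with it. If $i_0=1$ and $p$ is inert, translate the result to a vertex adjacent to the standard one. Summing over $\Delta$, we obtain an integral $C$-invariant form, whose reduction is an element $v\in\Pb^C$.

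Let $\theta$ be the sum of this integral form over $\CG$. Up to a unit, $\theta$ is the toric period of $g$ against the character $\eta_1\circ N_{K/\Q}$, whose conductor $c$ satisfies $c^2|D_K|=D_1D_2$. The explicit Waldspurger formula \cite[Thms.~1.2 and 1.8]{CST} gives $\theta^2=\langle\phi,\phi\rangle\,\mathcal L$ up to a $p$-adic unit. So $\theta$ is a unit, and $\lambda_n(v)\neq0$.
\end{proof}

\section{Selmer structures and the main conjecture}\label{s-MC}
This section proves Theorems~\ref{thm-local} and~\ref{thm-main}. The key step is Proposition~\ref{prop-cliff}, which turns the reciprocity laws into Clifford multiplication.

\subsection{Auxiliary primes}
Let $Z_0\subset H^1(K,\Tb)$ be the group of classes unramified outside $p$, and put $d=\dim Z_0$.

\begin{lem}\label{lem-Q}
There are distinct characters $\chi_1,\chi_2,\ldots\in\Xi$, integers $e_1,e_2,\dots$, and for every $k$ a set $Q_k=\{q_1,\dots,q_d\}$ of $k$-admissible primes, with the following properties.
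\begin{enumerate}
\item No non-zero class in $Z_0$ is locally trivial at all the primes in $Q_k$.
\item If $e_j\le k$, then $\chi_j^{p^k}=1$, and none of the elements $\lambda_n(\varphi_{\chi_j})$ and $\kappa_m(\varphi_{\chi_j})$ with $n,m\subset Q_k$ is killed by $p^{k-e_j}$.
\end{enumerate}
\end{lem}
\begin{proof}
The Lie algebra of the image of $G_K$ on $T$ is reductive with scalar centre, so $K_\infty\not\subset K(T)$. Fix $h\in G_K$ acting trivially on $T$, with non-trivial image in $\Gamma$. Let the $\chi_j$ be characters as in \eqref{eq-CV} with $\chi_j(h)\neq1$. Then $\chi_j(h)-\chi_j(h)^{-1}$ divides $p$.

We choose the primes one at a time. We require (2) for the subsets of $\{q_1,\dots,q_i\}$, with constants $e_{i,j}$ independent of $k$. For $i=0$ this is possible by \eqref{eq-CV}. Put $e_{i+1,j}=e_{i,j}+i+j+1$.

Suppose that $q_1,\dots,q_i$ have been chosen and that the classes of $Z_0$ trivial at these primes form a space of dimension $d-i>0$. Pick an eigenvector $c_0$ for complex conjugation in this space. Take $\tau$ of the same sign and $K'=K_k$ in \S\ref{ss-cheb}. By Lemma~\ref{lem-cheb}, the set of $u\in G'$ with $\ev_u(c_0)=0$ has measure at most $1/p$.

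Now let $c=\kappa_m(\varphi_{\chi_j})$, with $m\subset\{q_1,\dots,q_i\}$ and $e_{i+1,j}\le k$. By parts (1) and (3) of Lemma~\ref{lem-cheb}, $p^{k-e_{i,j}-1}c^{\lin}\ne0$. So the image of $p^{k-e_{i+1,j}}c^{\lin}$ has at least $p^{i+j+1}$ elements. The set of $u$ with $p^{k-e_{i+1,j}}\ev_u(c)=0$ thus has measure at most $p^{-i-j-1}$.

Since $1/p+\sum_{j\geq1}2^ip^{-i-j-1}<1$, some $u$ avoids all these sets. Let $q_{i+1}$ be a corresponding prime. By \eqref{eq-rec}, property (2) holds for $\lambda_{mq_{i+1}}$. It holds for $\kappa_{nq_{i+1}}$ as well, because its localisation at $q_{i+1}$ is a unit multiple of $\lambda_n$.
\end{proof}

From now on we identify subsets of $Q_k$ with subsets of $\{1,\dots,d\}$, and write $\emptyset$ for the level $1$. Let $\bV=\bigoplus_{i=1}^d(\Lambda\be_i\oplus\Lambda\bff_i)$ be a sum of hyperbolic planes, with $\langle\be_i,\bff_i\rangle=1$. After scaling bases, we identify $\bigoplus_iH^1(K_{q_i},\bT\otimes\Lambda_k)$ and its symmetric pairing with $\bV\otimes\Lambda_k$.

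For a Gorenstein quotient $R$ of $\Lambda_k$, let $\bG_k(R)\subset H^1(K,\bT\otimes R)$ be the group of classes unramified outside $pQ_k$.

\begin{lem}\label{lem-G}
Localisation identifies $\bG_k(R)$ with a Lagrangian in $(\bH\oplus\bV)\otimes R$, whose projection to $\bV\otimes R$ is split injective. We have $\bG_k(R)=\bG_k(\Lambda_k)\otimes R$.
\end{lem}
\begin{proof}
The socle of $\bT\otimes R$ is $\Tb$. It has no invariants over $K$, and inertia at each $\ell\mid N$ acts on $T$ through a conjugate of $\left(\begin{smallmatrix}1&\Z_p\\0&1\end{smallmatrix}\right)$. So the socle of $\bG_k(R)$ is $\bG_k(\F)$. By Lemma~\ref{lem-Q}(1), the map $\bG_k(R)\to\bV\otimes R$ is injective on the socle, and hence injective.

By Poitou--Tate duality, the image of $\bG_k(R)$ in $(\bH\oplus\bV)\otimes R$ is its own orthogonal complement. So its length is $d+2$ times that of $R$. Applying this to $\F$, we see that its socle has dimension $d+2$. As $R$ is self-injective, $\bG_k(R)$ is free of rank $d+2$, and it is a direct summand of any module containing it. The last assertion follows by comparing ranks.
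\end{proof}

\begin{lem}\label{lem-prim}
The map $(\lambda_n)_{n\subset Q_k}$ is injective on $\sS\otimes\F=\Pb^C$.
\end{lem}
\begin{proof}
The classes of $\bG_k(\F)$ lying in $L_0$ at $p$ project onto a Lagrangian of $\bV\otimes\F$. Every Lagrangian is complementary to a coordinate Lagrangian, spanned by the $\be_i$ for $i\in n$ and the $\bff_i$ for $i\notin n$. Such an $n$ satisfies the hypothesis of Proposition~\ref{prop-Kato}. By Theorem~\ref{thm-inj}, $\kappa_{nq}$ is injective for some admissible $q\notin Q_k$.

Suppose that $v\in\Pb^C$ is killed by all $\lambda_{n'}$ with $n'\subset Q_k$. For indefinite $m\subset Q_k$, the class $\kappa_m(v)$ is locally trivial at $Q_k$ by \eqref{eq-rec}. So it vanishes by Lemma~\ref{lem-Q}(1), and hence $\lambda_{mq}(v)=0$. It follows that $\kappa_{nq}(v)$ is locally trivial at $Q_k$ and at $q$. Therefore $\kappa_{nq}(v)=0$, and $v=0$.
\end{proof}

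\subsection{Passage to the limit}
For each $k$ we have the following data: the submodule $\bG_k(\Lambda_k)$, the maps $\lambda_n$ and $\kappa_m$, and the units $c(m,i)$. We add to these, for each Gorenstein quotient $R$ of $\Lambda_k$, the embedding into $\bG_k(R)$ of the group of classes unramified outside $p$.

For fixed $j$, the data induced over $\Lambda_j$ range over a finite set. By a diagonal argument they stabilise, for every $j$, along some sequence $k\to\infty$. In the limit we obtain a Lagrangian $\bG\subset\bH\oplus\bV$, units $c(m,i)\in\Lambda^\times$, and $\Lambda$-linear maps
\[ \lambda_n:\sS\to\Lambda,\qquad\kappa_m=(\kappa_m^p,\kappa_m^Q):\sS\to\bG\subset\bH\oplus\bV. \]
They satisfy \eqref{eq-rec} and Lemmas~\ref{lem-G} and~\ref{lem-prim}. For the empty set we recover $\sL$ or $\kappa$. By Lemmas~\ref{lem-Q}(2) and~\ref{lem-BK}, and since $H^1_\rf$ is closed and saturated,
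\begin{equation}\label{eq-lim}
\lambda_n(\varphi_{\chi_j})\ne0\ \text{ for all }n,j,\qquad
\kappa^p_m(\varphi_\chi)\in H^1_\rf(\Psi,T_\chi)\ \text{ for all }m\text{ and all }\chi\in\Xi.
\end{equation}

Put $\bW=\bG\cap\bV$. Since $\bG$ is Lagrangian, its projection to $\bV$ is an isomorphism onto $\bW^\perp$. So $\bW$ is an isotropic summand of rank $d-2$, and $\bG$ is the graph of an isomorphism
\begin{equation}\label{eq-graph}
\bW^\perp/\bW\cong\bH
\end{equation}
which changes the sign of the pairing.

\subsection{The spinor}
Let $\bE$ be the exterior algebra over $\Lambda$ on $\xi_1,\dots,\xi_d$, with its monomial basis $(\xi_n)$. It is the spinor module of $\bV$. The vector $\bff_i$ acts by $\xi_i\wedge$ and the vector $\be_i$ by $\partial/\partial\xi_i$, so that $x^2=\frac12\langle x,x\rangle$ for $x\in\bV$. Put
\[ \lambda(\alpha)=\sum_{n\text{ definite}}\lambda_n(\alpha)\,\xi_n\in\bE. \]

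\begin{prop}\label{prop-cliff}
After multiplying the $\lambda_n$ and $\kappa_m$ with non-empty index by suitable units of $\Lambda$, we have
\begin{equation}\label{eq-cliff}
x\cdot\lambda(\alpha)=\sum_{m\text{ \rm indefinite}}\langle x,\kappa_m^Q(\alpha)\rangle\,\xi_m\qquad(x\in\bV,\ \alpha\in\sS).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq-rec}, the identity says that $c(m,i)$ equals $s(m,i)=(-1)^{\#\{l\in m:\,l<i\}}$ for all $m$ and $i$.

Let $i\ne l$ and $m'=m\triangle\{i,l\}$. At an index other than $i$ and $l$, the classes $\kappa_m$ and $\kappa_{m'}$ lie on the same isotropic line. As $\bG$ is isotropic, \eqref{eq-rec} gives
\[ -\langle\kappa^p_m(\alpha),\kappa^p_{m'}(\alpha)\rangle=\bigl(c(m,i)c(m',i)+c(m,l)c(m',l)\bigr)\,\lambda_{m\triangle i}(\alpha)\,\lambda_{m\triangle l}(\alpha). \]
Specialise at $\chi_j$ and take $\alpha=\varphi_{\chi_j}$. By \eqref{eq-lim}, the left side vanishes and the two periods do not. So the first factor on the right vanishes at infinitely many characters, and hence
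\[ c(m,i)c(m',i)=-c(m,l)c(m',l). \]

The signs $s(m,i)$ satisfy the same relation. Regard $c/s$ as a $\Lambda^\times$-valued cochain on the edges of the $d$-dimensional cube, oriented from indefinite to definite vertices. We have shown that it is a cocycle. The cube is simply connected, so it is a coboundary, and this gives the required units.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-local}}
Let $\bE_0\subset\bE$ be the submodule killed by $\bW$. Write $\bE_0=\bE'\oplus\bE''$ for its parts of definite and indefinite parity. Choose a hyperbolic basis of $\bV$ adapted to $\bW$. It identifies $\bE_0$, up to a shift of parity, with the spinor module of $\bW^\perp/\bW$, an exterior algebra on two generators. In particular $\bE'$ and $\bE''$ are free direct summands of rank two, and Clifford multiplication is an isomorphism
\[ \bW^\perp/\bW\cong\Hom_\Lambda(\bE',\bE''). \]

We have $\kappa_m^Q(\alpha)\in\bW^\perp$, so \eqref{eq-cliff} shows that $\lambda(\alpha)\in\bE'$. By Lemma~\ref{lem-prim}, the map $\lambda:\sS\to\bE'$ is residually injective. Both modules have rank two, so it is an isomorphism. Together with \eqref{eq-graph} this gives
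\[ \bH\cong\Hom_\Lambda(\sS,\bE'')=\sS\otimes_\Lambda\sS',\qquad\sS'=\Hom_\Lambda(\wedge^2\sS,\bE''). \]
Under it, $\bH_\alpha=\alpha\otimes\sS'$ consists of the homomorphisms killing $\alpha$.

Let $\alpha$ be primitive, and let $\bL_\alpha\subset\bW^\perp$ be the preimage of $\bH_\alpha$. It is a summand of rank $d$ which kills the primitive vector $\lambda(\alpha)$. The annihilator of a primitive spinor is isotropic, because $x^2=\frac12\langle x,x\rangle$. So $\bL_\alpha$ is Lagrangian, and it is the full annihilator of $\lambda(\alpha)$ in $\bV$. This proves (1).

The same holds after any local base change, in particular over $\F$. So $x\mapsto x\cdot\lambda(\alpha)$ is a split injection of $\bV/\bL_\alpha$ into $\bE$. By \eqref{eq-cliff}, the vectors $\kappa_m^Q(\alpha)$ therefore span $\bL_\alpha^\perp=\bL_\alpha$. Hence
\begin{equation}\label{eq-span}
\text{the classes }\kappa_m^p(\alpha)\text{ span }\bH_\alpha.
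\end{equation}
Apply this over $\CO_\chi$ to $\alpha=\varphi_\chi$. By \eqref{eq-lim} we obtain $\varphi_\chi\otimes\sS'\subset H^1_\rf(\Psi,T_\chi)$. Both sides are summands of rank two, so they are equal. This proves (2).\qed

\subsection{Proof of Theorem~\ref{thm-main}}
Let $\alpha$ be primitive. Choose $n$ such that $\lambda_n(\alpha)$ is a unit. Let $(\be'_i,\bff'_i)$ be $(\bff_i,\be_i)$ for $i\in n$, and $(\be_i,\bff_i)$ for $i\notin n$. Then $\bE$ is the exterior algebra generated from $\xi_n$ by the $\bff'_i$.

As $\lambda_n(\alpha)$ is a unit, $\bL_\alpha$ is complementary to the span of the $\bff_i'$. So it has a basis $\be'_i-\sum_la_{il}\bff'_l$ with $(a_{il})$ alternating. The spinors killed by these vectors are the multiples of $\exp(\sum_{i<l}a_{il}\bff'_i\bff'_l)\,\xi_n$. Hence, for every definite $n'$,
\begin{equation}\label{eq-pf}
\lambda_{n'}(\alpha)=\pm\lambda_n(\alpha)\,\Pf\bigl((a_{il})_{i,l\in n\triangle n'}\bigr).
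\end{equation}
Put $M=(a_{il})_{i,l\in n}$.

Let $R$ be an Artinian Gorenstein quotient of $\Lambda$. Let $\Sel_\alpha(R)\subset H^1(K,\bT\otimes R)$ consist of the classes which are unramified outside $p$ and lie in $\bH_\alpha\otimes R$ at $p$. By Lemma~\ref{lem-G}, it is the intersection of $\bL_\alpha\otimes R$ with the span of the $\bff_i$. A vector $\sum_ix_i(\be_i'-\sum_la_{il}\bff'_l)$ lies in that span if and only if $x_i=0$ for $i\notin n$ and $(x_i)_{i\in n}$ is killed by $M$. So the coordinates along the $\bff_i$ with $i\in n$ give isomorphisms
\begin{equation}\label{eq-sel}
\Sel_\alpha(R)\cong\ker(M\otimes R),
\end{equation}
compatible as $R$ varies.

Taking the limit over $R=\Lambda_k$, we obtain $S_\alpha\cong\ker M$. As in the proof of Lemma~\ref{lem-G}, $\Sel_\alpha(\Lambda_k)$ is also the submodule of $X_\alpha^\vee$ killed by $(p^k,\gamma^{p^k}-1)$. Dualising \eqref{eq-sel} gives $X_\alpha\otimes\Lambda_k\cong\coker(M)\otimes\Lambda_k$ for all $k$. By compactness, $X_\alpha\cong\coker M$.

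In the definite case $M$ has even size, and $\sL(\alpha)=\pm\lambda_n(\alpha)\Pf(M)$ by \eqref{eq-pf}. This proves (1).

In the indefinite case $M$ has odd size, and $\kappa(\alpha)\in S_\alpha$ by \eqref{eq-span}. Let $P_i$ be the Pfaffian of the matrix obtained from $M$ by deleting row and column $i$. By \eqref{eq-rec} and \eqref{eq-pf}, the class $\kappa(\alpha)$ corresponds to the vector $\lambda_n(\alpha)\,(\pm P_i)_{i\in n}$ in $\ker M$. The cofactors of $M$ are $\pm P_iP_l$. So $M$ has corank one if and only if $\kappa(\alpha)\ne0$.

In that case $\ker M$ is reflexive of rank one, hence free. Let $\delta$ be a greatest common divisor of the $P_i$. Then $\kappa(\alpha)$ is $\delta$ times a generator of $\ker M$. The characteristic ideal of the torsion submodule of $\coker M$ is generated by the greatest common divisor of the cofactors, which is $\delta^2$. This proves (2).

Finally, $\sL$ or $\kappa$ is non-zero by \eqref{eq-CV}, and its target is torsion-free. So its kernel has rank at most one, which gives the last assertion.\qed

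\section{Specialisations}\label{s-spec}
This section deduces Corollary~\ref{cor-finite}, and makes the main conjecture explicit at supersingular primes ramified in $K$.

\subsection{Finite order characters}
\begin{proof}[Proof of Corollary~\ref{cor-finite}]
Enlarge $\CO$ so that $\CO=\CO_\chi$, and lift $\varphi_\chi$ to a primitive $\alpha\in\sS$. Take $R=\Lambda/(p^k,\gamma-\chi(\gamma))$ in \eqref{eq-sel}.

By Theorem~\ref{thm-local}(2), the local condition at $p$ is that of Bloch and Kato. The same holds at the other places, because the inertia invariants of $W$ are divisible by Assumption~\ref{ass}(2). So $H^1_\rf(K,T_\chi)$ is the kernel of the alternating matrix $\chi(M)$, and $\Sel(\chi)$ is dual to its cokernel.

The Pfaffian computations in the proof of Theorem~\ref{thm-main} now apply over $\CO$. They give the corollary with the non-vanishing of $\sL(\varphi_\chi)$ or $\kappa(\varphi_\chi)$ in place of that of the $L$-value. These conditions are equivalent by \eqref{eq-wald} and the Gross--Zagier formula.
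\end{proof}

\subsection{Supersingular ramified primes}
Suppose that $s=0$, $a_p(f)=0$ and $p\mid D_K$. Put
\[ \omega_j=\gamma^{p^j}-1,\qquad\Phi_j=\omega_j/\omega_{j-1},\qquad\tilde\omega_j=\prod_{1\le i<j,\ i\not\equiv j\,(2)}\Phi_i. \]
Let $u\in\Pi$ be a primitive spherical vector. Fix a ray in the tree whose $j$-th vertex has level $j$, in the sense of Lemma~\ref{lem-tree}. Translate $u$ to the $j$-th vertex and sum over $\Delta$. This gives an element
\[ u_j\in\Pi^{\Delta\times\Gamma_j}=\sS/\omega_j. \]
The elements $\sL(u_j)$ and $\kappa(u_j)$ are the usual theta element and Heegner class of conductor $p^j$. Let $\bH_\pm\subset\bH$ consist of the classes whose specialisation lies in $H^1_\rf(\Psi,T_\chi)$ for every $\chi$ of order $p^j$ with $(-1)^j=\pm1$.

\begin{cor}\label{cor-signed}
There are primitive vectors $\beta_\pm\in\sS$ such that $u_j=(-1)^{\lfloor j/2\rfloor}\tilde\omega_j\beta_\pm$ whenever $(-1)^j=\pm1$. We have $\bH_{\beta_\pm}=\bH_\pm$. Thus Theorem~\ref{thm-main} holds for both local conditions $\bH_\pm$, with the signed $p$-adic $L$-functions $\sL(\beta_\pm)$ or the signed Heegner classes $\kappa(\beta_\pm)$.
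\end{cor}
\begin{proof}
Since $a_p(f)=0$, we have $u_1\equiv-u_0\bmod\omega_0$, and $u_{j+1}\equiv-\Phi_ju_{j-1}\bmod\omega_j$ for $j\ge1$. As in Pollack \cite{Po}, it follows that $\tilde\omega_j$ divides $u_j$, and that the elements $(-1)^{\lfloor j/2\rfloor}u_j/\tilde\omega_j$ converge along each parity. Let $\beta_\pm$ be the limits.

They are congruent to $\pm u_0$ modulo $\omega_0$. The reduction of $u_0$ is the sum of two adjacent vertices in $\Pb=(\ind_{G_0}^G\F)/\mathsf T$. It is non-zero, since a non-zero element of the image of $\mathsf T$ has two vertices at distance at least two in its support. So $\beta_\pm$ is primitive.

If $\chi$ has order $p^j$ with $(-1)^j=\pm1$, then $\chi(\tilde\omega_j)\neq0$. So $\chi(\beta_\pm)$ is classical, and it is a unit multiple of $\varphi_\chi$. By Theorem~\ref{thm-local}(2), a class lies in $\bH_\pm$ if and only if its image in the free module $\bH/\bH_{\beta_\pm}$ vanishes at all these $\chi$. There are infinitely many of them, so $\bH_\pm=\bH_{\beta_\pm}$.
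\end{proof}

\end{document}
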